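\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{hp}[thm]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\vt}{\vartheta}
\newcommand{\w}{\wedge}
\newcommand{\st}{\mathrm{st}}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\cof}{cof}

\begin{document}
\title{A Surgery Triple of Associatives\\ in a Compact Manifold of Holonomy $G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compact manifold of holonomy $G_2$ containing a compact associative $3$-fold whose only singular point is modelled on the Harvey--Lawson $T^2$-cone. It persists along a wall in the moduli space of holonomy $G_2$ metrics. Along a path crossing the wall, one rigid associative degenerates to it and two emerge. This realizes, for torsion-free $G_2$-structures, the transition conjectured by Joyce \cite[Conjecture 5.3]{J4}.
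\end{abstract}

\section*{Introduction}
The paper has an abstract part and a concrete part. In \S\ref{s1} we perturb a symmetric singular special Lagrangian to a singular associative, and desingularize the latter in three ways. In \S\ref{s2} we carry this out in a compact manifold of holonomy $G_2$.

The outcome is Theorem \ref{main}. It gives a path $\ph_s$ of holonomy $G_2$ structures on a compact $7$-manifold $M$, and at $s=0$ a compact associative $P$ with exactly one Harvey--Lawson singular point. For $s<0$ there is a rigid associative $N^1_s$, and for $s>0$ there are two, $N^2_s$ and $N^3_s$. They are Dehn fillings of the regular part of $P$ and converge to $P$ as $s\to0$. Thus their contribution to a plain count of associatives changes parity at $s=0$. We do not claim that they are the only associatives near $P$.

There are three building blocks. The first is a K3 surface $S$ with a long neck which is nearly a Gibbons--Hawking space over $T^2\times\R$. The second is a circle-invariant special Lagrangian in the product of this neck with a $2$-torus. It comes from a periodic Monge--Amp\`ere equation, and is singular where it meets the fixed points of the circle action. The third is a resolution $M$ of $(T^3\times S)/\Z_2^2$. The group acts freely on the special Lagrangian, removes its deformations, and identifies its four singular points.

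\medskip
\noindent{\bf Earlier work.}
The transition above, called a surgery triple by Donaldson and Scaduto \cite{DS}, is one of the degenerations on which Joyce's proposal for counting associatives \cite{J4} is based. The closest result is due to Bera \cite{B1}. He proves that the transition takes place along a path of coclosed $G_2$-structures, provided that a suitably nondegenerate singular associative is given. To our knowledge no associative with a Harvey--Lawson singularity was known in a compact manifold of holonomy $G_2$, where the metric has only finitely many moduli. The examples in \cite{J1,CHNP,DPW,B2} are nonsingular. The gluing in \S\ref{s13} is essentially a case of Bera's theorem; we prove it directly in the form we need.

Several techniques are borrowed. Moving the vertex and the tangent cone, and finding the sides of the wall from cohomology, follow Joyce's special Lagrangian theory \cite{J2,J3}. Placing a torus-invariant singular model in a small bubble of the ambient space, and then perturbing it, is used by Imagi \cite{I} for special Lagrangians in almost Calabi--Yau $3$-folds. The reduction to a real Monge--Amp\`ere equation is that of Esfahani and Li \cite{EL}, who work on polygons with the fixed points at the vertices. The K3 metrics are equivariant versions of those of Hein, Sun, Viaclovsky and Zhang \cite{HSVZ}, and the resolution is that of Joyce and Karigiannis \cite{JK}.

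\section{Abstract Construction}\label{s1}
We state the hypothesis in \S\ref{s11}, construct the singular associative in \S\ref{s12}, and desingularize it in \S\ref{s13}.

\subsection{Building Blocks}\label{s11}
A $3$-fold in a manifold with a $G_2$-structure $\ph$ is {\it associative} if $\iota_n{*\ph}$ vanishes on it for every vector $n$. We write $D$ for the linearization of this equation, and call a compact associative {\it rigid} if $\ker D=0$.

Let $(W;\om,\Om)$ be a Ricci-flat Calabi--Yau $3$-fold, not necessarily complete. Give $W\times\R$, with last coordinate $y_3$, the $G_2$-structure $dy_3\w\om+\re\Om$. A special Lagrangian in $W\times\{0\}$ is associative. Its normal fields are pairs $(f,\al)$ of a function and a $1$-form, and by McLean \cite{M}
\begin{equation}\label{D}
D(f,\al)=(d^*\al,\;df+*d\al),
\end{equation}
up to signs which play no part below. On $\C^3\times\R$ we denote this $G_2$-structure by $\ph_\st$.

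The cone of Harvey and Lawson \cite{HL} and its first smoothing are the special Lagrangians
\begin{align*}
C&=\{z\in\C^3:|z_1|=|z_2|=|z_3|,\ z_1z_2z_3\ge0\},\\
L_1&=\{z\in\C^3:|z_1|^2-1=|z_2|^2=|z_3|^2,\ z_1z_2z_3\ge0\}\cong S^1\times\R^2.
\end{align*}
Permuting the coordinates gives $L_2$ and $L_3$. Put $\rho=|z|$ and $\vt_i=\arg z_i$. Near infinity $L_i$ is the graph over $C$ of $\xi_i+O(\rho^{-3})$, where $\xi_i=(0,\pm\frac12d\vt_i)$ with a sign independent of $i$. Fix
\[\la=-9/10,\qquad\mu=11/10=\la+2.\]

\begin{lem}\label{cone}
{\bf(a)} The degrees in $[-1,\mu]$ of the homogeneous solutions of $Dv=0$ on $C$ are $-1,0,1$. Those of degree $-1$ form a plane. Those of degrees $0$ and $1$ are the normal parts of the affine vector fields in $\fa:=\R^7\oplus\mathfrak m$, where $\mathfrak m\subset\mathfrak g_2$ is a complement to the stabilizer $\mathfrak t^2$ of $C$.

{\bf(b)} The solutions on $L_i$ which are $O(\rho^\la)$ are the multiples of one field $\eta_i=\xi_i+O(\rho^{-3})$.
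\end{lem}
\begin{proof}
(a) The spectrum of the flat link of $C$ begins $0,2,6,8$, with multiplicities $1,6,6,6$. The corresponding harmonic functions of nonnegative degree have degrees $0,1,2,2.37\ldots$. In a solution of degree $\nu>-1$ the function $f$ is harmonic. If $f=0$, then $\al=dh$ with $h$ harmonic of degree $\nu+1$. So only $\nu=0,1$ occur, with multiplicities at most $7$ and $12$, and $\fa$ attains these. In degree $-1$, exactness of $*df$ forces $f=0$, and $\al$ is a harmonic $1$-form on the link.

(b) Let $\eta_i$ be half the normal part of the dilation field. Its $1$-form generates $H^1(L_i;\R)$. A decaying solution has $f=0$. After subtracting a multiple of $\eta_i$ we have $\al=dh$, with $h$ harmonic and $O(\rho^{1/10})$. No harmonic function on $C$ has degree in $(0,1)$. Hence $h$ has a limit at infinity and is constant.
\end{proof}

Our data depend on a large parameter $\ell$. A quantity is {\it tame} if it is $O(\ell^N)$ for some $N$, and {\it negligible} if it is $O(\ell^{-N})$ for all $N$. A metric has {\it tame geometry} if its diameter, its inverse injectivity radius and each derivative of its curvature are tame. For a submanifold we also require this of each derivative of the second fundamental form and of the inverse tubular radius. Constants in local elliptic estimates are then tame.

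Let $K$ be a finite group with a nontrivial character $w:K\to\{\pm1\}$. A form $\al$ is {\it odd} if $k^*\al=w(k)\al$ for all $k\in K$. Suppose that for each large $\ell$ we are given the following:
\begin{itemize}
\item a manifold $W$ with a free $K$-action and a smooth path of Calabi--Yau structures $(\om_s,\Om_s)$, $|s|\le s_0$, with $\re\Om_s$ invariant and $\om_s,\im\Om_s$ odd;
\item a compact $K$-invariant special Lagrangian $\Sigma$ in $(W;\om_0,\Om_0)$, whose singular points form one orbit and whose regular part $\Sigma'$ is connected.
\end{itemize}
Let $K$ act on $y_3$ through $w$. Then $U:=(W\times(-1,1))/K$ carries a path of $G_2$-structures $\ph^0_s$, and $P_0:=\Sigma/K$ is $\ph^0_0$-associative with one singular point $o$. Put $\varpi:=\partial_s\om_s|_{s=0}$, restricted to $\Sigma'$.

\begin{hp}\label{H}
{\bf(a)} A chart of $W$ identifies a neighbourhood of $o$ with a ball $B\subset\C^3\times\R$ independent of $\ell$. On $B$ the form $\ph^0_s$ is independent of $s$, has bounded derivatives, and is $\ph_\st+O(\rho^2)$. Moreover $P_0$ is there the graph over $C$ of a field whose $k$-th derivative is $O(\rho^{6/5-k})$. These bounds are uniform in $\ell$.

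{\bf(b)} Outside any fixed smaller ball, $P_0\subset U$ has tame geometry, and the derivatives of $\ph^0_s$ in space and in $s$ are tame. The $K$-manifold $\Sigma'$ is independent of $\ell$. Its metric is bi-Lipschitz, with a tame constant, to a fixed invariant metric $g_0$ which is conical near the singular points.

{\bf(c)} $H^1(\Sigma;\R)$ has no nonzero odd element.

{\bf(d)} There is an odd closed $1$-form $\kappa$ on $\Sigma'$, independent of $\ell$ and $O(\rho^{-1})$ at the singular points, with $|\int_{\Sigma'}\kappa\w\varpi|\ge1$. The three integrals $\delta_i:=\int\kappa\w d\vt_i$ over the link at $o$ are nonzero and independent of $\ell$.
\end{hp}

\subsection{Perturbation of the Singular Associative}\label{s12}
Extend $\rho$ to $P_0$, comparable to $1$ outside $B$. Let $E^k_\nu$ be the space of normal fields $v$ such that $\rho^{-\nu}v$ is bounded in $C^{k,1/2}$, derivatives being taken at the scale $\rho$. Let $\chi$ be a fixed cut-off function supported in $B$ and equal to $1$ near $o$. Let $e$ be the derivative of the associative equation with respect to $s$. For $P_0$ and $\ph^0_s$ it vanishes on $B$, and in the notation of \eqref{D} it is $(e_0,*\varpi)$ for a tame function $e_0$.

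We use the same notation for any associative with one singular point modelled on $C$, in any path of $G_2$-structures. We call the associative {\it nondegenerate} if
\begin{equation}\label{op}
E^1_\la\oplus\R\to E^0_{\la-1},\qquad(v,s)\mapsto Dv+se
\end{equation}
is an isomorphism. If it is a graph over $C$ of order $\rho^\mu$, then $D(\chi\xi_i)\in E^0_{\la-1}$, because $\mu-3=\la-1$. In the nondegenerate case there is then a unique $c_i\in\R$ such that
\begin{equation}\label{ci}
D(\chi\xi_i+v)+c_ie=0\quad\text{for some }v\in E^1_\la.
\end{equation}

\begin{thm}\label{T1}
Assume Hypothesis \ref{H}. For each $\ell$ let $\ph_s$ be a smooth path of $G_2$-structures on $U$ such that $\ph_s-\ph^0_s$ and its $s$-derivative are negligible in every $C^k$. For large $\ell$ there are a negligible $s_*$ and a compact $\ph_{s_*}$-associative $P$ homeomorphic to $P_0$. It is embedded except at one point, where in a suitable chart it is a graph over $C$ of order $\rho^\mu$. It is nondegenerate, and $c_i=c\,(\delta_i+o(1))$ as $\ell\to\infty$, with $c=c(\ell)\ne0$ independent of $i$.
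\end{thm}

Since the error is negligible, tame estimates for the model are enough. The next three lemmas provide them. Normal fields on $P_0$ are the odd pairs $(f,\al)$ on $\Sigma'$. In this subsection $\lesssim$ allows a tame factor.

\begin{lem}\label{L2}
If $v$ and $\rho\nabla v$ are bounded on $P_0$, then $\|v\|_{L^2}+|s|\lesssim\|Dv+se\|_{L^2}$.
\end{lem}
\begin{proof}
Cutting $v$ off at radius $\rho$ changes $Dv$ by $O(\rho^{1/2})$ in $L^2$. So we may suppose that $v=(f,\al)$ has compact support in $\Sigma'$. Put $I=\|Dv+se\|_{L^2}$.

The form $d\al+s\varpi$ is closed, so $*(d\al+s\varpi)$ is orthogonal to $df$. Hence both have norm $\lesssim I$. Since $\kappa\in L^2$ and
\[\int\kappa\w(d\al+s\varpi)=s\int\kappa\w\varpi,\]
we get $|s|\lesssim I$, and then $\|d\al\|+\|d^*\al\|\lesssim I$. Odd functions have mean zero, so the Poincar\'e inequality for $g_0$ gives $\|f\|\lesssim I$.

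We claim that $\al=\al_0+dh$, with $h$ odd and $\|\al_0\|\lesssim\|d\al\|$. It suffices to prove this for $g_0$. On the cones, let $h_1$ be the radial integral of $\al$ from the vertex, and put $\al_1=\al-dh_1$. Then $\al_1$ has no radial component and $\partial_\rho\al_1=\iota_{\partial_\rho}d\al$. The Cauchy--Schwarz inequality gives $\|\al_1\|\lesssim\|d\al\|$. Let $\chi_0$ be a fixed invariant cut-off function on the cones, equal to $1$ near the vertices. The form
\[\al'=\al-d(\chi_0h_1)-\chi_0\al_1\]
is supported in a fixed compact manifold with boundary $\Sigma_0\subset\Sigma'$, and $\|d\al'\|\lesssim\|d\al\|$. By Hodge theory on $\Sigma_0$, it differs by a form of norm $\lesssim\|d\al'\|$ from an odd closed form whose pull-back to $\partial\Sigma_0$ vanishes. The latter defines an odd class in $H^1(\Sigma;\R)$. By (c) it is the differential of an odd function which is locally constant on $\partial\Sigma_0$. Extending this function by constants proves the claim.

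Now $\|h\|\lesssim\|dh\|\lesssim\|\al\|+I$. In the induced metric we have
\[\|\al\|^2=\langle\al,\al_0\rangle+\langle d^*\al,h\rangle\lesssim I\|\al\|+I^2.\qedhere\]
\end{proof}

For $X\in\fa$ the field $DX^\perp$ is a linear algebraic expression in the Lie derivative of $\ph^0_0$ along $X$. By (a) it is $O(\rho)$. We therefore have a second operator
\begin{equation}\label{op2}
E^1_\mu\oplus\fa\oplus\R\to E^0_{\mu-1},\qquad(v,X,s)\mapsto D(v+\chi X^\perp)+se.
\end{equation}

\begin{lem}\label{inv}
For $P_0$, the operators \eqref{op} and \eqref{op2} have tame inverses.
\end{lem}
\begin{proof}
We use the theory of Lockhart and McOwen \cite{LM}. On $C$ the operator $D:E^1_\nu\to E^0_{\nu-1}$ is invertible unless $\nu$ is the degree of a homogeneous solution. On a conically singular space it is Fredholm for the same $\nu$. When $\nu$ passes such a degree, the index drops by its multiplicity and solutions acquire the corresponding term in their expansion.

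By (a), the operators on $P_0$ and on $C$ differ near $o$ by a relative error $O(\rho^{1/5})$, uniformly in $\ell$. So the following hold on a small fixed ball, with uniform constants.

(i) For $\nu=\la,\mu$, the operator $D:E^1_\nu\to E^0_{\nu-1}$ has a bounded right inverse.

(ii) A solution $v\in E^1_\la$ of $Dv=0$ is, on a smaller ball, the sum of an $X^\perp$ with $X\in\fa$ and a field in $E^1_\mu$. Both are bounded by $\|v\|_{L^2}$.

For (ii), cut $v$ off and use invertibility at the weight $\la$. Then raise the weight in steps smaller than $1/5$, subtracting an $X^\perp$ on passing $0$ and $1$, as Lemma \ref{cone}(a) allows.

Suppose that $Dv+se=g\in E^0_{\nu-1}$, with $v\in E^1_\la$ and $\nu\in\{\la,\mu\}$. Subtract from $v$ a cut-off of the local solution given by (i), and call the result $v'$. It satisfies (ii) near $o$. So Lemma \ref{L2} applies, and $\|v'\|_{L^2}+|s|\lesssim\|g\|$. Interior estimates and (ii) then bound $v'$ in $E^1_\mu\oplus\fa$. This proves both estimates, and shows that \eqref{op2} is onto if \eqref{op} is.

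Finally $D$ is formally self-adjoint, so its indices at the weights $\la$ and $-2-\la$ are opposite. By Lemma \ref{cone}(a) and this duality they differ by $2$. Thus $D$ has index $-1$ on $E^1_\la$, and \eqref{op} is injective of index $0$.
\end{proof}

\begin{lem}\label{const}
For $P_0$ we have $c_i\int\kappa\w\varpi=\pm\frac12|K|\,\delta_i$, with a sign independent of $i$.
\end{lem}
\begin{proof}
Lift the solution of \eqref{ci} to an odd pair $(f,\al)$. The function $f$ is harmonic and $O(\rho^\la)$ with $\la>-1$. So it is bounded, hence constant, hence zero. Therefore $d\al=-c_i\varpi$, and $c_i\,\kappa\w\varpi=d(\kappa\w\al)$. Apply Stokes' theorem outside the balls of radius $\rho$. The $|K|$ boundary components contribute equally, and each gives $\pm\frac12\delta_i+O(\rho^{1+\la})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Choose a smooth map $\sigma\mapsto R(\sigma)\in GL_7(\R)$, defined for $3$-forms near $\ph_\st$, with $R(\sigma)^*\sigma=\ph_\st$ and $R(\ph_\st)=1$. For small $X=(X_0,X_1)\in\fa$, cut off the affine map
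\[z\mapsto X_0+R(\ph_s|_{X_0})\,e^{X_1}z\]
by $\chi$, to get a diffeomorphism $\Phi_{X,s}$ of $U$. The structure $\ph'=\Phi_{X,s}^*\ph_s$ equals $\ph_\st$ at $o$. Let $F(v,X,s)$ be the normal field on $P_0$ which records the restrictions of $\iota_n{*\ph'}$ to the graph of $v$, for $n$ normal to $P_0$. It vanishes exactly when the graph is $\ph'$-associative. Since $\ph'-\ph^0_0=O(\rho)$, it maps a neighbourhood of $0$ in $E^1_\mu\oplus\fa\oplus\R$ smoothly to $E^0_{\mu-1}$.

Define $F^0$ in the same way from $\ph^0_s$. Then $F^0(0)=0$, and $dF^0(0)$ is \eqref{op2}. The map $F^0$ is pointwise a smooth function of $(v/\rho,\nabla v,X,s)$. By (a), (b) and $\mu>1$, its second derivative is tame on a ball whose inverse radius is tame. On that ball $F-F^0$ is negligible in $C^1$. Lemma \ref{inv} and the contraction principle give a negligible zero $(v_*,X_*,s_*)$ of $F$, at which $dF$ is invertible.

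Let $P$ be the image under $\Phi_{X_*,s_*}$ of the graph of $v_*$. Elliptic regularity on annuli gives $\nabla^kv_*=O(\rho^{\mu-k})$ for all $k$. The operators $D$ for $P$ and $P_0$ differ, relatively, by $\rho^{\mu-1}$ times a negligible factor, and the fields $e$ differ negligibly. Hence $P$ is nondegenerate, and its constants $c_i$ differ negligibly from those of Lemma \ref{const}. As $\int\kappa\w\varpi$ is tame, the last assertion follows.
\end{proof}

\subsection{The Three Desingularizations}\label{s13}
We now fix $\ell$ so large that $c_1,c_2,c_3\ne0$. We replace $\ph_s$ by $\Phi_{X_*,s}^*\ph_s$, and translate $s$ so that $s_*=0$.

\begin{thm}\label{T2}
For each $i$ and all small $\tau>0$ there is a compact embedded rigid $\ph_{s_i(\tau)}$-associative, obtained by gluing $\tau L_i$ into $P$. It converges to $P$ as a current when $\tau\to0$. The function $s_i$ is continuous, and $s_i(\tau)=c_i\tau^2+o(\tau^2)$.
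\end{thm}
\begin{proof}
Near $o$, write $P$ as the graph over $C$ of $u_P=O(\rho^\mu)$. For $\rho\ge R\tau$, with $R$ large and fixed, $\tau L_i$ is the graph of $u_\tau=\tau^2\xi_i+O(\tau^4\rho^{-3})$. Let $\chi_\tau$ be a function of $\rho/\tau$ which vanishes for $\rho\le R\tau$ and equals $1$ for $\rho\ge2R\tau$. Join $\tau L_i$ to $P$ by the graph of $\chi_\tau u_P+\chi u_\tau$, and call the result $N_\tau$. Define $E^k_\nu$ on $N_\tau$ as before, and let $F_\tau(v,s)$ be the associative equation for graphs over it.

We first estimate the error. Where $\rho\le2R\tau$ it is $O(\tau^{\mu-1})$. Where $\chi$ varies it is $O(\tau^2)$. In between, it vanishes if we replace $u_\tau$ by $0$. It also vanishes if we replace $(u_P,\ph_0)$ by $(0,\ph_\st)$. So it is bounded by the product $\tau^2\rho^{-2}\cdot\rho^{\mu-1}$. The same holds for derivatives, and therefore
\begin{equation}\label{err}
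\|F_\tau(0,0)\|_{E^0_{\la-1}}=O(\tau^2).
\end{equation}

Choose a compactly supported field $\sigma$ on $L_i$ with $\langle\eta_i,\sigma\rangle=1$. Put $\pi_\tau(v)=\tau^{-\la}\langle v(\tau\,\cdot),\sigma\rangle$. We claim that
\begin{equation}\label{lin}
(dF_\tau(0,0),\pi_\tau):E^1_\la\oplus\R\to E^0_{\la-1}\oplus\R
\end{equation}
has an inverse bounded uniformly in $\tau$. Its index is zero, since $N_\tau$ is closed and of odd dimension. If the claim fails, there are $\tau_n\to0$ and $(v_n,s_n)$ of norm $1$ whose images tend to $0$. By nondegeneracy, $s_n\to0$ and $v_n\to0$ locally on $P\setminus\{o\}$. By the Schauder estimates, $\rho^{-\la}|v_n|$ is then bounded below at some points with $\rho\to0$. Rescale at these points. The limit is a nonzero $O(\rho^\la)$ solution of $Dv=0$, either on $C$, or on $L_i$ and orthogonal to $\sigma$. Both contradict Lemma \ref{cone}.

On a ball of radius $O(\tau^2)$ the derivative of $F_\tau$ varies by $O(\tau^2\tau^{\la-1})=O(\tau^{1/10})$. So \eqref{err} and the contraction principle give a solution $(v_\tau,s_i(\tau))$ of $F_\tau=0$, $\pi_\tau=0$. It has norm $O(\tau^2)$ and is continuous in $\tau$. Its graph is smooth and embedded, because $|v_\tau|/\rho+|\nabla v_\tau|=O(\tau^{1/10})$, and it converges to $P$.

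Along a subsequence, $\tau^{-2}(\chi u_\tau+v_\tau,\,s_i(\tau))$ converges locally on $P\setminus\{o\}$ to some $(\chi\xi_i+v,\,c)$ with $v\in E^1_\la$. The limit solves the linearized equation, so $c=c_i$ by \eqref{ci}.

It remains to prove rigidity. Let $D_\tau$ be the derivative of $F_\tau$ in $v$ at the solution, and put $\eta_\tau=\chi\,\tau^{-1}\eta_i(\cdot/\tau)$. The relative difference between $D_\tau$ and the operator of $\tau L_i$ is $O(\rho^{\mu-1}+\tau^2\rho^{\la-1})$. Since $\eta_\tau=O(\rho^{-1})$, the field $D_\tau\eta_\tau$ is bounded in $E^0_{\la-1}$. Suppose that $D_\tau$ has a kernel for a sequence $\tau\to0$. By the bound for \eqref{lin}, the kernel contains a field $\eta_\tau+v$ with $\pi_\tau(v)=0$, and $v$ is bounded in $E^1_\la$. In the limit we obtain a solution of \eqref{ci} with $c_i=0$, which is a contradiction.
\end{proof}

\section{Example}\label{s2}
We construct the K3 surface in \S\ref{s21}, the $G_2$-manifold in \S\ref{s22}, and the special Lagrangian in \S\ref{s23}. In \S\ref{s24} we deduce the following.

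\begin{thm}\label{main}
There are a compact $7$-manifold $M$ and a smooth path $\ph_s$, $|s|<s_1$, of torsion-free $G_2$-structures of holonomy $G_2$ with the following properties.

{\bf(a)} $(M,\ph_0)$ contains a compact connected associative $P$ which is embedded except at one point, where it is modelled on the Harvey--Lawson cone.

{\bf(b)} The nearby holonomy $G_2$ structures to which $P$ deforms with its singularity form a smooth hypersurface in the moduli space, transverse to the path.

{\bf(c)} There are compact embedded rigid $\ph_s$-associatives $N^1_s$ for $s<0$, and $N^2_s,N^3_s$ for $s>0$. They are obtained by gluing the three smoothings of the cone into $P$, and converge to $P$ as currents when $s\to0$.

{\bf(d)} $N^1_s$ and $N^2_s$ are rational homology spheres, and $b_1(N^3_s)=1$.
\end{thm}

\subsection{The K3 Surface}\label{s21}
Let $K=\{1,k_1,k_2,k_3\}\cong\Z_2^2$, with $w(k_1)=w(k_2)=-1$. It acts on $T=\R^2/\Z^2$ by
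\begin{equation}\label{act}
k_1u=(\tfrac12-u_1,u_2+\tfrac12),\quad k_2u=(u_1+\tfrac12,\tfrac12-u_2),\quad k_3u=-u,
\end{equation}
and on $T\times\R$ fixing the last coordinate $u_3$.

We recall the Gibbons--Hawking ansatz. Let $V>0$ be harmonic on an open set of $T\times\R$. Let $\theta$ be a connection form of period $2\pi$ on a circle bundle, with $d\theta=*dV$. Then
\begin{equation}\label{GH}
\om_i=du_i\w\theta+V\,du_j\w du_k,\qquad(i,j,k)\text{ cyclic},
\end{equation}
is a hyperk\"ahler triple with metric $V|du|^2+V^{-1}\theta^2$. It extends smoothly over one added point, a {\it nut}, at each pole of $V$ of the form $1/(2|u-p|)$. If $K$ acts with $V$ invariant and $\theta$ odd, then
\begin{equation}\label{sym}
k_i^*\om_i=\om_i,\qquad k_i^*\om_j=-\om_j\quad(j\ne i).
\end{equation}

We begin with the two ends of the K3 surface. On $Z=\C P^1\times\C P^1$ put
\[G=t_1+t_1^{-1}+\sqrt2\,(t_2+t_2^{-1}),\qquad k_1(t_1,t_2)=(1/\bar t_1,\bar t_2),\qquad k_3(t_1,t_2)=(-t_1,-t_2).\]

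\begin{lem}\label{dP}
The anticanonical curve $\{t_1t_2G=0\}$ is smooth and equivariantly isomorphic to $T$. Its normal bundle has a $K$-invariant holomorphic section with eight simple zeros. They form a free orbit $A$ and the fixed set $A'$ of $k_3$. On the fibres over $A'$, $k_3$ acts as $-1$. The involution $k_1$ has fixed points in $Z\setminus T$.
\end{lem}
\begin{proof}
The curve is a double cover of the $t_1$-line, branched at the roots of $t_1^4-6t_1^2+1$. These have cross-ratio $1/2$, so the curve is a square torus. The fixed points of $k_3$ in $Z$ are the four points with $t_1,t_2\in\{0,\infty\}$. They lie on the curve, and $dk_3=-1$ there. The involution $k_2$ is free. The fixed set $\{|t_1|=1,\ t_2\in\R P^1\}$ of $k_1$ misses the curve, since $2<2\sqrt2$. A free antiholomorphic involution of a square torus is a glide reflection parallel to a side. Taking the origin in $A'$ gives \eqref{act}.

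The polar part of $(t_1+t_1^{-1})/G$ is an invariant section of the normal bundle, which has degree $8$. It vanishes on $A'$ and on $A=\{(\pm i,\pm i)\}$.
\end{proof}

Let $E\to T$ be the unit normal bundle, and $\sigma$ the section of $E$ over $T\setminus(A\cup A')$ given by the lemma. We use the following result of Tian and Yau \cite{TY}, with the asymptotics of \cite[\S3, Proposition 3.4]{HSVZ}. The surface $Z\setminus T$ carries a complete hyperk\"ahler triple. Its K\"ahler form $\om_3$ has a potential which differs by a decaying function from a multiple of $(-\log|S_T|^2)^{3/2}$, where $S_T$ is a defining section of $T$. After scaling, the normal exponential map identifies the end with $E\times(z_0,\infty)$, and the triple differs by $O(e^{-\delta z})$, with all derivatives, from the Calabi model. This model is \eqref{GH} with height coordinate $z$, with $V=16\pi z$, and with the Chern connection $\theta_0$ of constant curvature on $E$.

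The potential and its pull-back by $k\in K$ solve the same complex Monge--Amp\`ere equation, and their difference decays. They agree by the maximum principle. So \eqref{sym} holds. We take the exponential map of an invariant metric on $Z$, so that the identification is equivariant.

We next construct the neck. Place sixteen nuts at
\[A\times\{0\},\qquad A'\times\{1\},\qquad A'\times\{3\},\qquad A\times\{4\}.\]
This set is invariant under $K$ and under $j(u)=(-u_1,-u_2,4-u_3)$. The Green's function of $T\times\R$ with pole $1/(2|u|)$ is even in $u_3$. Its average over $T$ is $-\pi|u_3|$, and its other Fourier modes decay exponentially. Let $V_0$ be the sum of its translates to the nuts, plus the constant for which
\begin{equation}\label{mean}
\int_TV_0(\cdot,0)=0.
\end{equation}
Then $V_0=16\pi u_3+O(e^{2\pi u_3})$ as $u_3\to-\infty$. Put $V=\ell^2+V_0$.

Over $\{u_3<3\}$ define a circle bundle as follows. Take $E$ away from the upward vertical rays issuing from the nuts. Take the trivial bundle, with the action $k(u,e^{it})=(ku,e^{iw(k)t})$, away from the downward rays. Identify the two by $\sigma$. Then attach a second copy over $\{u_3>1\}$ by the map $(u,e^{it})\mapsto(ju,e^{-it})$ of the trivial bundle over $\{1<u_3<3\}$.

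The group $K\times\langle j\rangle$ acts on this bundle. Its curvature class is that of $*dV$, as one sees on a horizontal torus and on small spheres about the nuts. By averaging we get an odd connection $\theta$, independent of $\ell$, with $d\theta=*dV$ and $j^*\theta=-\theta$. Let $S_0$ be the part $\{|u_3|<\frac12\}$ of the resulting Gibbons--Hawking space. By Lemma \ref{dP}, $K$ acts freely on its closure.

\begin{thm}\label{K3}
For large $\ell$ there is a K3 surface $S$ with a $K$-action and a hyperk\"ahler triple satisfying \eqref{sym}. Both $k_1$ and $k_3$ have fixed points. The surface contains $S_0$ equivariantly, and there its triple differs from \eqref{GH} negligibly in every $C^k$.
\end{thm}
\begin{proof}
As $u_3\to-\infty$, the form $\theta-\theta_0$ is the sum of an exponentially small form and an odd closed form on the base. The latter is exact, because $k_3=-1$ on $H^1(T;\R)$. An equivariant gauge transformation removes it.

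Put $z=u_3+\ell^2/16\pi$. Near $z=\ell^2/32\pi$ both the neck and $Z\setminus T$ differ from the Calabi model by differentials of negligible $1$-forms. These are obtained by integrating from $u_3=-\infty$ and from $z=+\infty$ respectively. Cut them off equivariantly to join the two spaces, and attach a second copy of $Z\setminus T$ using $j$, which preserves \eqref{GH}.

We obtain a closed $4$-manifold $S$ with a closed definite triple satisfying \eqref{sym}. Its metric has tame geometry. Indeed, near a nut it is close to the Taub--NUT metric of scale $\ell^{-1}$, and elsewhere on the neck $V$ is comparable to $\ell^2$. Write $\om_i\w\om_j=2Q_{ij}\,\mathrm{vol}$. Then $Q-1$ is negligible in every $C^k$, and so is $\nabla\om_i$.

Seek closed corrections
\[\beta_i=dd^*\Bigl(\sum_jh_{ij}\om_j\Bigr)+\sum_ja_{ij}\om_j,\]
where the functions $h_{ij}$ have mean zero and the $a_{ij}$ are constants. Write the self-dual part of $\beta_i$ as $\sum_jB_{ij}\om_j$. By the Weitzenb\"ock formula, $B=\frac12\Delta h+a$ up to an operator of negligible norm. The Ricci curvature is negligible and the diameter is tame, so the first eigenvalue of $\Delta$ has tame inverse. Hence $(h,a)\mapsto B$ has a tame inverse on H\"older spaces.

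The triple $\om+\beta$ is hyperk\"ahler if
\[2BQ=1-Q-\bigl(\beta_i\w\beta_j/2\,\mathrm{vol}\bigr)_{ij}.\]
The contraction principle gives a unique small solution. It is equivariant by uniqueness, and negligible in every $C^k$ by elliptic regularity.

The Euler characteristic of $S$ is $4+16+4=24$, so $S$ is a K3 surface. The involution $k_1$ has fixed points by Lemma \ref{dP}, and $k_3$ fixes the fibres over $A'\times(1,3)$.
\end{proof}

\subsection{The $G_2$-Manifold}\label{s22}
Let $T^3$ be the quotient of $\R^3$ by the lattice spanned by $(1,0,0)$, $(0,1,0)$ and $(\frac12,0,1)$. Let $K$ act on it by
\[k_1x=(x_1+\tfrac12,\tfrac12-x_2,-x_3),\qquad k_3x=(-x_1,-x_2,x_3).\]
Then $k_2$ translates $x_2$ by $\frac12$ and acts freely. The fixed sets of $k_1$ and $k_3$ are nonempty unions of circles, parallel to the $x_1$-axis and the $x_3$-axis respectively. On them $x_2\in\frac14\Z$.

Choose a smooth even function $b\ge0$ of period $\frac12$ with $\int_0^1b=1$, vanishing near $\frac14\Z$ and near the values of $u_1$ on $A$. For small $|s|$ put
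\[dy_1=\ell\,dx_1,\qquad dy_2=\ell\,(1+s\,b(x_2))\,dx_2,\qquad dy_3=\ell\,dx_3.\]
By \eqref{sym}, the torsion-free $G_2$-structure
\begin{equation}\label{prod}
dy_1\w dy_2\w dy_3-\sum_idy_i\w\om_i
\end{equation}
on $T^3\times S$ is $K$-invariant. It is independent of $s$ near the singular set of $M_0=(T^3\times S)/K$.

Identify $\{x_3=0\}$ with $T^2=\R^2/\Z^2$ and put $W=T^2\times S_0$. Using the triple \eqref{GH}, define
\begin{equation}\label{CY}
\om_s=dy_1\w dy_2-\om_3,\qquad\Om_s=-(dy_1+i\,dy_2)\w(\om_1-i\om_2).
\end{equation}
These data are as in \S\ref{s11}. The set $U$ is relatively compact in the regular part of $M_0$. By Theorem \ref{K3}, \eqref{prod} differs negligibly from $\ph^0_s$ on $U$, and so do the $s$-derivatives.

\begin{thm}\label{G2}
Fix a large $\ell$. There is a resolution $M\to M_0$ carrying, for each small $t>0$, a smooth path $\ph_{t,s}$ of torsion-free $G_2$-structures of holonomy $G_2$. As $t\to0$, the forms $\ph_{t,s}$ and $\partial_s\ph_{t,s}$ converge smoothly on $U$, uniformly in $s$, to \eqref{prod} and its $s$-derivative.
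\end{thm}
\begin{proof}
We use \cite[Theorem 1.1]{JK}. It applies to an involution of a compact torsion-free $G_2$-manifold whose fixed locus carries a nowhere vanishing closed and coclosed $1$-form. It resolves the quotient by a manifold with the same fundamental group, carrying torsion-free $G_2$-structures.

Take the involution $k_1$ of $(T^3\times S)/\langle k_2\rangle$, with $s=0$. Its fixed locus is the image of those of $k_1$ and $k_3$, whose components $k_2$ permutes freely. Each component is thus the Riemannian product of a circle and a surface, and has a parallel $1$-form. Let $M$ be the resolution.

Write $M_0=(\R^3\times S)/\Gamma$. By Armstrong \cite{A}, $\pi_1(M_0)$ is the quotient of $\Gamma$ by the subgroup generated by the elements with fixed points. Products of parallel half-turns lifting $k_3$ or $k_1$ give the translations $(1,0,0)$, $(0,1,0)$ and $(0,0,2)$. So $\pi_1(M)$ is finite, and every torsion-free $G_2$-structure on $M$ has holonomy $G_2$ \cite[Proposition 10.2.2]{J1}.

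To introduce $s$ we recall how the structures are found; compare \cite{CGH} for continuous families. In \cite[\S6]{JK} closed $G_2$-structures $\ph'_t$ are constructed, with $3$-forms $\nu_t$ such that $d^*\nu_t=d^*\ph'_t$. They satisfy the hypotheses of \cite[Theorem 11.6.1]{J1}, in the form \cite[Theorem 2.7]{JK}. These hypotheses bound $\nu_t$, the curvature and the injectivity radius. Outside a shrinking neighbourhood of the exceptional set, $\ph'_t$ is the orbifold structure and $\nu_t=0$.

Replace $\ph'_t$ by \eqref{prod} on the support of $b$, and call the result $\ph'_{t,s}$. The hypotheses still hold, uniformly in $s$. The proof of that theorem \cite[\S\S11.6--11.8]{J1} gives a torsion-free $\ph_{t,s}=\ph'_{t,s}+\beta$, where $\beta$ is exact and
\begin{equation}\label{Jeq}
d^*\bigl(\beta-\nu_t-H_s(\beta)\bigr)=0.
\end{equation}
Here $H_s(\beta)$ is the sum of $\frac13\langle\beta,\ph'_{t,s}\rangle\nu_t$ and a pointwise function of $\beta$ vanishing to second order. Both $\beta$ and $\nu_t$ tend to $0$ in $C^0$ as $t\to0$.

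Thus $H_s$ has a small pointwise Lipschitz constant. Equation \eqref{Jeq} says that $\beta-\nu_t-H_s(\beta)$ is $L^2$-orthogonal to all exact forms. Testing with the difference of two solutions shows that the $C^0$-small solution is unique. In the same way the linearization is injective, and remains so when $H_s$ is scaled to zero. Being elliptic, it is invertible. By the implicit function theorem $\beta$ is smooth in $s$.

Differentiate the orthogonality relation in $s$ and test with $\partial_s\beta$. The coefficients depend on $s$ only on the support of $b$, where they are independent of $t$ and $\nu_t=0$. So $\|\partial_s\beta\|_{L^2}=O(\|\beta\|_{L^2})\to0$. Near $\overline U$, the equations $d\beta=0$ and \eqref{Jeq} form an elliptic system independent of $t$. Interior estimates now give the smooth convergence of $\beta$ and $\partial_s\beta$ to $0$.
\end{proof}

\subsection{The Special Lagrangian}\label{s23}
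Put $\ep=\ell^{-2}$. Let $\psi$ be the sum of $\frac12(u_1^2+u_2^2)$ and a $K$-invariant function on $T$. Define
\[\Sigma=\{u_3=0,\ x_1=-\partial_2\psi,\ x_2=\partial_1\psi\}\subset W.\]
This set is $K$-invariant. By \eqref{GH} and \eqref{CY}, at $s=0$ the form $\im\Om_s$ vanishes on it, and $\om_s$ restricts to $(\ell^2\det\nabla^2\psi-V)\,du_1\w du_2$. So $\Sigma$ is special Lagrangian exactly when
\begin{equation}\label{MA}
\det\nabla^2\psi=1+\ep V_0(\cdot,0)\quad\text{on }T\setminus A.
\end{equation}

Let $r$ be a positive invariant function on $T\setminus A$, equal near $A$ to the distance from $A$. Near $A$ the right side of \eqref{MA} is $1+\ep/2r$ plus $\ep$ times a smooth function. The radial solution for $1+\ep/2r$ is
\[\psi_\ep(r)=\int_0^r\sqrt{t^2+\ep t}\,dt.\]
Its Hessian has radial eigenvalue $mq$ and angular eigenvalue $m$, where
\[m=\sqrt{1+\ep/r},\qquad q=\frac{r+\ep/2}{r+\ep}\in[\tfrac12,1].\]
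Let $\psi^0$ be $\frac12(u_1^2+u_2^2)$ plus a fixed cut-off of $\psi_\ep-\frac12r^2$ about each point of $A$. The error $\mathcal E=1+\ep V_0-\det\nabla^2\psi^0$ is smooth on $T$ and $O(\ep)$ in every $C^k$.

Fix $\gamma=8/5$. Let $Y$ be the space of functions $g$ with $r^{2-\gamma}g$ bounded in $C^{0,1/2}$ at the scale $r$. Let $X$ be the space of functions $h$ on $T$, modulo constants, with $\nabla^2h\in Y$. Such an $h$ lies in $C^{1,\gamma-1}$, and differs by $O(r^\gamma)$ from its affine Taylor polynomial at each point of $A$. Put $\mathcal Lh=m^{-1}\langle\cof\nabla^2\psi^0,\nabla^2h\rangle$. In polar coordinates near $A$,
\begin{equation}\label{L}
\mathcal Lh=h_{rr}+q\,(r^{-1}h_r+r^{-2}h_{\vt\vt}).
\end{equation}
Away from $A$ it converges to the flat Laplacian $\Delta_T=\partial_1^2+\partial_2^2$ as $\ep\to0$. Choose a nonzero invariant smooth function $\varsigma\ge0$ supported away from $A$.

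\begin{lem}\label{MAlin}
The map $X\oplus\R\to Y$, $(h,a)\mapsto\mathcal Lh+a\varsigma$, has an inverse bounded uniformly for small $\ep$.
\end{lem}
\begin{proof}
With $\Delta_T$ in place of $\mathcal L$ the map is invertible, since $1<\gamma<2$. By the continuity method it suffices to prove a uniform estimate for the convex combinations of $\mathcal L$ and $\Delta_T$. These also have the form \eqref{L}, with $q=q(r)\in[\frac12,1]$.

Suppose that the estimate fails along a sequence $(h_n,a_n)$ of norm $1$, with $\ep_n\to0$. A limit in $C^1(T)$ solves $\Delta_Th+a\varsigma=0$ on all of $T$. So $a=0$ and $h$ is constant. Subtract from $h_n$ its affine Taylor polynomial near $A$. By the Schauder estimates, $r^{-\gamma}|h_n|$ is then bounded below at some points with $r\to0$. Rescaling there gives a nonzero $v$ on $\R^2\setminus\{0\}$ with $|v|=O(r^\gamma)$ everywhere, annihilated by \eqref{L} for some $q(r)\in[\frac12,1]$.

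We show that every Fourier mode $v_n$ of $v$ vanishes. For $n=0$ we have $v_0'=c\exp(-\int q\,dr/r)$, which is incompatible with $v_0=O(r^\gamma)$ at $0$ unless $v_0=0$. For $|n|=1$ we have $(v_n/r)'=c\exp(-\int(2+q)\,dr/r)$, and the same conclusion follows because $\gamma>1$. For $|n|\ge2$ the bounded function $f=r^{-\gamma}v_n$ of $\log r\in\R$ satisfies
\[f''+(2\gamma-1+q)f'+\bigl(\gamma^2-\gamma+q(\gamma-n^2)\bigr)f=0.\]
The last coefficient is at most $-6/25$, so $f=0$ by the maximum principle.
\end{proof}

\begin{thm}\label{MAsol}
For small $\ep$, equation \eqref{MA} has a solution $\psi=\psi^0+h$ with $h$ invariant and $|\nabla^kh|=O(\ep r^{\gamma-k})$ for every $k\ge2$.
\end{thm}
\begin{proof}
We solve
\[\mathcal Lh+a\varsigma=m^{-1}(\mathcal E-\det\nabla^2h).\]
Since $\gamma>3/2$, we have $r^{\gamma-2}/m\le\ep^{\gamma-2}$. So the quadratic term has Lipschitz constant $O(\ep^{\gamma-1})$ on a ball of radius $O(\ep)$ in $X$. Lemma \ref{MAlin} gives a unique solution in such a ball, and it is invariant by uniqueness. Elliptic regularity on annuli gives the higher derivatives.

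The solution satisfies $\det\nabla^2\psi+am\varsigma=1+\ep V_0$. The map $\nabla\psi:T\to T$ is continuous of degree one, and Stokes' theorem gives $\int\det\nabla^2\psi=1$. By \eqref{mean}, $a=0$.
\end{proof}

\begin{thm}\label{ver}
After all lengths are multiplied by $\ell$, the data $(W;\om_s,\Om_s;\Sigma)$ satisfy Hypothesis \ref{H}. The ratio $\delta_1:\delta_2:\delta_3$ is $-2:1:1$ or $1:-2:1$.
\end{thm}
\begin{proof}
(a) Near a nut $p\in A\times\{0\}$, use the standard coordinates $(\zeta_1,\zeta_2)\in\C^2$ in which $u-p$ is the Hopf map and its horizontal part is $\zeta_1\zeta_2$. They are independent of $\ell$, and on $\{u_3=0\}$ we have $|\zeta_1|^2=|\zeta_2|^2=r$. The triple \eqref{GH} differs from the flat one by the pull-backs of smooth $2$-forms in $u$. After rescaling by $\ell$ it converges to the Taub--NUT triple, and is Euclidean up to a uniform quadratic error.

Let $y=y_1+iy_2$, centred at the singular point. By Theorem \ref{MAsol}, on $\Sigma$ we have
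\[y=i\,\frac{\zeta_1\zeta_2}{\sqrt r}\sqrt{1+r/\ep}+O(\ell\ep r^{\gamma-1}),\]
with the corresponding bounds on derivatives. The coordinates $z=\ell\,(\bar\zeta_1,\bar\zeta_2,-iy)$ are unitary at the origin for the rescaled structure \eqref{CY}, and $\rho^2$ is comparable to $r/\ep$. So $\Sigma$ is a graph over $C$ of order $\rho^3+\rho^{2\gamma-2}$, and $2\gamma-2=6/5$. Since $C$ is special Lagrangian for it, the holomorphic volume form at the origin is $\pm dz_1\w dz_2\w dz_3$. Exchanging $z_1$ and $z_2$ corrects the sign if necessary. The structure is independent of $s$ here, by the choice of $b$.

(b) The regular part $\Sigma'$ is the circle bundle over $T\setminus A$. It is a graph with tame derivatives where $r/\ep$ is bounded below. Its metric is
\[V|du|^2+V^{-1}\theta^2+\ell^2|\nabla^2\psi\,du|^2.\]
Here $V$ is comparable to $\ell^2m^2=\ell^2+1/r$, and $|\nabla^2\psi|=O(m)$. So the metric is tamely bi-Lipschitz to $r^{-1}|du|^2+r\theta^2$, which is bi-Lipschitz to a conical metric.

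(c) The fibres of $\Sigma\to T$ collapse over $A$, so $H^1(\Sigma;\R)=H^1(T;\R)$. On this space $k_3=-1$, whereas $w(k_3)=1$.

(d) On $\Sigma'$ we have $d\theta=\partial_3V_0\,du_1\w du_2$. The four nuts at height $0$ contribute nothing to this form. Each of the other twelve contributes a smooth form on $T$ of integral $\pi$. Hence $d\theta$ has an odd primitive $a$ on $T\setminus A$ which is $-\frac32d\vt$ plus a smooth form near each of the four points of $A$. Put $\kappa=\theta-a$. Before rescaling,
\[\varpi=\ell^2b(x_2)\,dx_1\w dx_2,\qquad\Bigl|\int\kappa\w\varpi\Bigr|=2\pi\ell^2.\]
On the link, $\theta$ tends to $\pm\frac12(d\vt_1-d\vt_2)$, and $d\vt=-(d\vt_1+d\vt_2)$. So the class of $\kappa$ is $\pm(d\vt_1+2\,d\vt_2)$ or $\pm(2\,d\vt_1+d\vt_2)$. Together with $d\vt_3=-d\vt_1-d\vt_2$, this gives the stated ratios.
\end{proof}

\subsection{The Wall and the Surgery Triple}\label{s24}
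\begin{proof}[Proof of Theorem \ref{main}]
In Theorem \ref{G2} choose $t=t(\ell)$ so small that $\ph_{t,s}-\ph^0_s$ and its $s$-derivative are negligible on $U$. Multiply lengths by $\ell$, and call the resulting path $\ph_s$. By Theorem \ref{ver}, Theorem \ref{T1} applies. Fix a large $\ell$ and translate $s$ so that $s_*=0$. This proves (a).

For (b), recall that $dF$ is invertible at the solution found in \S\ref{s12}. Its restriction to the variables $(v,X)$ is therefore injective, with a one-dimensional cokernel spanned by $e$. Near $[\ph_0]$ the moduli space is a manifold, represented by a smooth family of $G_2$-structures \cite[Theorem 10.4.4]{J1}. For this family the implicit function theorem reduces $F=0$ to the vanishing of one smooth function on the moduli space. Our path is obtained from a path in the family by diffeomorphisms, and these do not change the class of $e$ in the cokernel. So the function has nonzero derivative along the path, which proves (b).

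By Theorems \ref{T1} and \ref{ver}, one of $c_1,c_2$ has the sign of $c_3$ and the other has the opposite sign. After exchanging the labels $1,2$ and reversing $s$ if necessary, we have $c_1<0$ and $c_2,c_3>0$. Theorem \ref{T2} and the intermediate value theorem give (c).

For (d), each $N^i_s$ is the free quotient by $K$ of a Dehn filling of $\Sigma'$. The meridians of $L_1$ and $L_2$ are the circles on which one of $\zeta_1,\zeta_2$ is constant. So these two fillings are the level sets $\{u_3=\pm\frac14\}$ in $S_0$, which are circle bundles over $T$ of degrees $4$ and $8$. Their first real cohomology is $H^1(T;\R)$, which has no nonzero $K$-invariant element. Hence $N^1_s$ and $N^2_s$ are rational homology spheres.

The meridian of $L_3$ is the fibre of $\Sigma'\to T\setminus A$. So $H^1(N^3_s;\R)=H^1((T\setminus A)/K;\R)$. The space $(T\setminus A)/K$ is a real projective plane with one point removed, and therefore $b_1(N^3_s)=1$.
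\end{proof}

\end{document}
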